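\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\Large\bf Intersection cohomology and small faces of polytopes}\\

{\small
\begin{quote}
\noindent{\em Abstract.} We prove that, for every $k$, every convex polytope of sufficiently large dimension has a $k$-dimensional face with at most $2k$ facets. Cubes show that this bound is optimal. The proof averages over faces, weighting each one by the intersection cohomology of its normal cone.
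\end{quote}}

\section{Introduction}
{\bf Background.} Every 3-polytope has a 2-face with at most five sides, and Kalai \cite{K90} showed that every 5-polytope has a 2-face with at most four sides. His {\bf cube--simplex conjecture} predicts that every polytope of sufficiently large dimension has a $k$-face that is a simplex or a combinatorial cube. A weaker conjecture, going back to Perles and Kalai, asks only for a $k$-face whose size is bounded in terms of $k$; see \cite{K90,MKK}. If size is measured by the number of facets, then the best bound that one can hope for is $2k$, because every face of a cube is a cube.

For $k=3$, Meisinger, Kleinschmidt, and Kalai \cite{MKK} obtained a finite bound for rational polytopes of dimension at least 9. De Loera, Fang, Guo, Lu, and Zheng \cite{DFGLZ} recently took up the question of the optimal bound, and showed that every polytope of dimension at least 15 has a 3-face with at most 13 facets. We know of no bound in the literature for any $k\geq4$. Much more is known for simple polytopes. The cube--simplex conjecture holds for them \cite{DFGLZ}, and Nikulin \cite{Nikulin} proved that their $k$-faces have at most $2k+o(1)$ facets on average as the dimension grows. Khovanskii \cite{Khovanskii} extended Nikulin's estimate to polytopes that are simple in edges; see also \cite{Timorin}.\\
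\\
{\bf Results.} We determine the optimal bound for all $k$ and all convex polytopes.

\begin{theorem}\label{main}
For every $k\geq1$, there is an integer $d(k)$ such that every convex polytope of dimension at least $d(k)$ has a $k$-face with at most $2k$ facets.
\end{theorem}

In particular, every polytope of large dimension has a 3-face with at most six facets, and hence with at most eight vertices.\footnote{Our $d(k)$ is effective but enormous, so Theorem \ref{main} says nothing about dimension 15.} The source of the constant $2k$ is a weighted version of Nikulin's inequality that is valid for every polytope (Theorem \ref{nikulin}). We do not prove the cube--simplex conjecture, though Theorem \ref{main} implies it for polytopes without triangles (Corollary \ref{cube}).\\
\\
{\bf Methods.} We weight each face by the value at 1 of the toric $g$-polynomial of its normal cone \cite{St87}. This is a Kazhdan--Lusztig--Stanley polynomial \cite{St92}, and we use both its defining recursion and its interpretation as the Poincar\'e polynomial of an intersection cohomology stalk \cite{BBFK,BL,Karu}. Theorem \ref{nikulin} has an error term, which is small when a typical $(k-1)$-face lies in many $k$-faces in the weighted sense. This is automatic for simple polytopes, but in general we have to pass to a suitable face. We first find a large face whose number of facets is linear in its dimension (Proposition \ref{linear}), and then use a maximum principle to find a face of it on which the error is small (Proposition \ref{defect}).

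\section{The weights}
We count $\emptyset$ and $P$ among the faces of a polytope $P$. We write $F\lessdot G$ if $F$ is a facet of $G$, and $\nu(G)$ for the number of facets of $G$. The {\bf rank} of $F$ is $\rk F:=\dim F+1$. Every interval $[F,G]$ is the face lattice of a polytope of rank $r_{FG}:=\rk G-\rk F$.

For nonempty faces $F\leq G$, let $\sigma_{FG}$ be the normal cone of $G$ at $F$, taken in the dual of the vector space parallel to $G$. It is a pointed cone of dimension $r_{FG}$, and its faces are the cones $\sigma_{EG}$ with $F\leq E\leq G$. Its {\bf $g$-polynomial} $g_{FG}(t)=\sum_i g_i(F,G)t^i$ is determined by the conditions that $g_{GG}=1$, that $\deg g_{FG}<r_{FG}/2$ for $F<G$, and that
\begin{equation}\label{KLS}
t^{r_{FG}}g_{FG}(t^{-1})=\sum_{F\leq E\leq G}(t-1)^{r_{FE}}g_{EG}(t).
\end{equation}
This defines a polynomial $g_\sigma(t)$ for every pointed cone $\sigma$, which depends only on its face lattice and is unchanged by taking pyramids \cite{St87}. We define the {\bf weight} $w(F,G):=g_{FG}(1)$. Differentiating Equation \eqref{KLS} at $t=1$ gives
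\begin{equation}\label{covers}
\sum_{F\lessdot E\leq G}w(E,G)=\sum_i(r_{FG}-2i)\,g_i(F,G).
\end{equation}

\begin{example}
If $G$ is simple, then all weights are 1. If $G$ is an octahedron and $F$ is a vertex, then $g_{FG}=1+t$, and Equation \eqref{covers} reads $4=3+1$.
\end{example}

Let $S$ be the ring of polynomial functions on a real vector space $V$, with linear functions in degree 1, and let $S_\sigma$ be the corresponding ring for the span of a cone $\sigma\subset V$. For a graded $S$-module $M$, put $\overline M:=M/S_{>0}M$. Every fan in $V$ carries a {\bf combinatorial intersection cohomology sheaf} $\cL$, which assigns to each subfan a graded module over the conewise polynomial functions. We write $\cL(\sigma,\partial\sigma)$ for the kernel of $\cL(\sigma)\to\cL(\partial\sigma)$. The following facts are proved in \cite{BBFK,BL,Karu}; see \cite{Braden} for a survey.

\begin{theorem}\label{IH}
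All restriction maps of $\cL$ are surjective, and the following statements hold.
\begin{enumerate}
\item The modules $\cL(\sigma)$ and $\cL(\sigma,\partial\sigma)$ are free over $S_\sigma$, with generators counted by $g_\sigma(t)$ and $t^{\dim\sigma}g_\sigma(t^{-1})$, respectively.
\item If $\Sigma$ is the normal fan of a $d$-polytope and $\ell$ is its support function, then $\cL(\Sigma)$ is free over $S$, and $\ell^{d-2i}:\overline{\cL(\Sigma)}_i\to\overline{\cL(\Sigma)}_{d-i}$ is an isomorphism for all $i\leq d/2$.
\item If a fan $\Sigma$ subdivides a cone $\sigma$, then $\cL(\sigma)$ is a direct summand of $\cL(\Sigma)$.
\end{enumerate}
\end{theorem}

In particular, $g_{FG}$ has non-negative coefficients. Its constant term is 1, so all weights are positive.

\begin{lemma}\label{pull}
Let $n(F)$ be the number of facets of $P$ that contain $F$. If $\emptyset<F<P$, then
$$w(F,P)\leq\sum_{F\lessdot E}\Big(1-\frac{n(E)}{n(F)}\Big)w(E,P).$$
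\end{lemma}

\begin{proof}
Fix a facet $H\geq F$. The pyramids $\sigma_{EP}+\sigma_{HP}$, where $F\lessdot E\not\leq H$, are the maximal cones of a subdivision $\Sigma$ of $\sigma_{FP}$. The module $\cL(\Sigma)$ embeds in the sum of its stalks at these cones. Comparing ranks in Theorem \ref{IH}(3), we obtain $w(F,P)\leq\sum_{F\lessdot E\not\leq H}w(E,P)$. Now average over $H$.
\end{proof}

The next lemma rests on an identity of Kalai (see the appendix to \cite{Braden}), which we prove in the form that we need. Let
$$u(F,G):=2^{-r_{FG}}g_{FG}(4)=\sum_i 2^{-(r_{FG}-2i)}g_i(F,G).$$

\begin{lemma}\label{harmonic}
There are numbers $x(H,G)\geq0$ such that, for all nonempty $F\leq G$,
$$\sum_{F\leq H<G}w(F,H)\,x(H,G)=r_{FG}\,w(F,G)$$
and
$$\sum_{F\leq H<G}u(F,H)\,x(H,G)\geq\tfrac54\,r_{FG}\,u(F,G).$$
\end{lemma}

\begin{proof}
We work in the incidence algebra of the poset of nonempty faces over $\mathbb{Z}[t,t^{-1}]$. It has an involution $\bar f_{FG}(t):=t^{r_{FG}}f_{FG}(t^{-1})$ and a derivation $(\partial f)_{FG}:=r_{FG}f_{FG}+(1-t)f'_{FG}$, which satisfy $\partial\bar f=t^{-1}\overline{\partial f}$. Equation \eqref{KLS} says that $\bar g=\kappa g$, where $\kappa_{FG}=(t-1)^{r_{FG}}$. Since $\partial\kappa=0$, the element $X:=g^{-1}\partial g$ satisfies $X=\bar g^{-1}\partial\bar g=t^{-1}\bar X$. In other words, $X_{HG}(t)=t^{r_{HG}-1}X_{HG}(t^{-1})$.

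Both $g$ and $g^{-1}$ have degree at most $(r-1)/2$ on intervals of rank $r>0$, and $\partial g$ vanishes on the diagonal. Thus $X_{HG}$ has degree at most $(r_{HG}-1)/2$, and agrees with $(\partial g)_{HG}$ in that degree. It follows that $X_{HG}=x(H,G)\,t^{(r_{HG}-1)/2}$, where $x(H,G)=(j+1)g_j(H,G)$ if $r_{HG}=2j+1$, and $x(H,G)=0$ if $r_{HG}$ is even.

Evaluating $gX=\partial g$ at $t=1$ gives the first statement. Evaluating it at $t=4$, with $r=r_{FG}$, gives
$$2^{r-1}\sum_Hu(F,H)\,x(H,G)=\sum_i\big(r-\tfrac34i\big)4^ig_i(F,G)\geq\tfrac58\,r\,2^ru(F,G),$$
which is the second.
\end{proof}

\section{Two inequalities}
Let $P$ be a $d$-polytope, and let $f_j$ be its number of $j$-faces. Let $M_j$ be the module of sections of $\cL$ on the subfan of the normal fan that consists of all cones of codimension at least $j$. We have exact sequences of $S[\ell]$-modules
\begin{equation}\label{ses}
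0\to K_j\to M_j\to M_{j+1}\to0,\qquad K_j:=\bigoplus_{\dim F=j}\cL(\sigma_{FP},\partial\sigma_{FP}).
\end{equation}
Our first inequality is in the spirit of the applications of the hard Lefschetz theorem in \cite{K91} and \cite{HW}.

\begin{proposition}\label{heavy}
If $0\leq j\leq(d-1)/2$, then $f_j\leq(j+2)f_{j+1}$.
\end{proposition}

\begin{proof}
By Theorem \ref{IH}(1), $\overline{K_i}$ has dimension $f_i$ in degree $d-i$ and vanishes in higher degrees. By the Koszul resolution of $S_\sigma$, the space $\Tor_1^S(K_i,\R)$ has dimension $if_i$ in degree $d-i+1$ and vanishes in higher degrees. Since $M_{j+1}$ is filtered by the modules $K_i$ with $i>j$, we have
$$\dim(\overline{M_{j+1}})_{d-j-1}\leq f_{j+1}\qquad\text{and}\qquad\dim\Tor_1^S(M_{j+1},\R)_{d-j}\leq(j+1)f_{j+1}.$$
The second bound and the sequence \eqref{ses} give $f_j\leq(j+1)f_{j+1}+\dim(\overline{M_j})_{d-j}$.

Since $\overline{M_j}$ is a quotient of $\overline{M_0}$, Theorem \ref{IH}(2) shows that $\ell:(\overline{M_j})_{d-j-1}\to(\overline{M_j})_{d-j}$ is surjective. On each summand of $K_j$, the function $\ell$ acts as an element of $S_1$. Our surjection therefore factors through $(\overline{M_{j+1}})_{d-j-1}$, and so $\dim(\overline{M_j})_{d-j}\leq f_{j+1}$.
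\end{proof}

For the second inequality, we need a weak form of Green's hyperplane restriction theorem \cite{Green}.

\begin{lemma}\label{green}
Let $R$ be a polynomial ring in $j+1$ variables over $\R$, let $N$ be a graded $R$-module generated by finitely many elements of degree 0, and let $p\geq1$. For generic $y\in R_1$, we have $p\dim(N/yN)_p\leq j\dim N_{p-1}$.
\end{lemma}

\begin{proof}
Choose $y_1,\ldots,y_{p+j}\in R_1$ in general position. The products of $p$ distinct $y_i$ form a basis of $R_p$: there are $\dim R_p$ of them, and each is the only one that is nonzero on the line where the other $j$ forms vanish. Hence $N_p$ has a basis consisting of such products times elements of $N_0$. Each basis element lies in $y_iN_{p-1}$ for at least $p$ values of $i$, so some $y=y_i$ satisfies $(p+j)\dim yN_{p-1}\geq p\dim N_p$. This is an open condition on $y$, and it implies the lemma.
\end{proof}

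Consider the weighted counts
$$w_k(P):=\sum_{\dim F=k}w(F,P)\qquad\text{and}\qquad I_k(P):=\sum_{\dim F=k}\nu(F)\,w(F,P).$$
Their ratio $I_k(P)/w_k(P)$ is an average of the numbers of facets of the $k$-faces. Equation \eqref{covers} tells us that
\begin{equation}\label{I}
I_k(P)=\sum_{\dim E=k-1}\ \sum_i(r_{EP}-2i)\,g_i(E,P).
\end{equation}

\begin{theorem}\label{nikulin}
If $1\leq k\leq d$, then $I_k(P)\leq2k\,w_k(P)+(k-1)\,w_{k-1}(P)$.
\end{theorem}

\begin{proof}
Put $j=k-1$, and omit $P$ from the notation. Write the Hilbert series of $K_j$, $M_j$, and $M_k$ as $a(t)/(1-t)^{d-j}$, $b(t)/(1-t)^{d-j}$, and $c(t)/(1-t)^{d-k}$. By \eqref{ses} and Theorem \ref{IH}(1), the numerators are polynomials with $b(1)=w_j$, $c(1)=w_k$, and $b-a=(1-t)c$. Equation \eqref{I} gives $2a'(1)=(d-j)w_j+I_k$, and therefore
\begin{equation}\label{moment}
w_k=a'(1)-b'(1)=\tfrac12(d-j)w_j+\tfrac12I_k-b'(1).
\end{equation}
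It will thus suffice to prove that $b'(1)\leq\frac d2w_j+jw_k$.

Since $M_0$ is free and $K_i$ has depth $d-i$, induction shows that $M_i$ has depth at least $d-i$. Reducing \eqref{ses} modulo $d-k$ generic linear forms, we obtain an exact sequence $0\to K\to M\to C\to0$ of modules over a polynomial ring $R$ in $j+1$ variables, where $C$ has Hilbert series $c(t)$. For generic $y\in R_1$, the module $Q:=M/yM$ has Hilbert series $b(t)$. We also have $R_{>0}K=yK$, since $R$ acts on each summand of $K$ through a polynomial ring in one variable.

Let $\gr^p$ denote the $p^{\text{th}}$ graded piece of the filtration by powers of $R_{>0}$. As a graded $\R[\ell]$-module, $\gr^pQ$ is a quotient of $R_p\otimes\overline{M_0}$. Theorem \ref{IH}(2) implies that $\dim(\gr^pQ)_{p+i}\geq\dim(\gr^pQ)_{p+d-i}$ for $i\leq d/2$, so the mean degree of $\gr^pQ$ is at most $p+d/2$. This gives
\begin{equation}\label{mean}
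b'(1)\leq\tfrac d2w_j+\sum_n\sum_{p\geq1}p\dim(\gr^pQ)_n.
\end{equation}

Fix $n$, and let $N$ be the quotient of $M$ by the submodule generated by the elements of $K$ of degree less than $n$. Then $N_{n-1}=C_{n-1}$, and $N_n/yN_{n-1}=Q_n$ because $R_{>0}K=yK$. It follows that $(\gr^pQ)_n$ is a quotient of $(\gr^pN)_n/y(\gr^{p-1}N)_{n-1}$. The $R$-module $\bigoplus_{q\geq0}(\gr^qN)_{n-p+q}$ is generated by its $q=0$ part and does not depend on $y$. Only finitely many pairs $(n,p)$ are relevant, so we may assume that Lemma \ref{green} applies to all of these modules. It says that
$$p\dim(\gr^pQ)_n\leq j\dim(\gr^{p-1}N)_{n-1}.$$
Summing over $p$ gives at most $j\dim C_{n-1}$, so the double sum in \eqref{mean} is at most $jc(1)=jw_k$.
\end{proof}

\begin{example}
If $P$ is a product of two $n$-gons and $k=2$, then Theorem \ref{nikulin} says that $6n^2\leq4(n^2+2n)+2n^2$. Thus the error term cannot be omitted.
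\end{example}

\section{Faces with few flags}
The goal of this section is Proposition \ref{linear}. A {\bf flag} of a polytope $P$ of rank $r$ is a chain $\emptyset=F_0\lessdot F_1\lessdot\cdots\lessdot F_r=P$. Let $\phi(P)$ be the number of flags. For a composition $\alpha=(\alpha_1,\ldots,\alpha_q)$ of $r$, let $f_\alpha(P)$ be the number of chains from $\emptyset$ to $P$ whose successive rank differences are $\alpha_1,\ldots,\alpha_q$.

\begin{lemma}\label{sort}
If $\alpha$ is a composition of $r=\rk P$ with $q$ parts, then $P$ has a face $F$ with
$$\rk F\geq\max(r/q,\sqrt r)\qquad\text{and}\qquad\phi(F)\leq r^{qr}\phi(P)/f_\alpha(P).$$
\end{lemma}

\begin{proof}
If $\alpha_i\leq\alpha_{i+1}$, replace these parts by $\alpha_i+1$ and $\alpha_{i+1}-1$, discarding the latter if it is zero. By Proposition \ref{heavy}, applied to intervals of rank $\alpha_i+\alpha_{i+1}$, the new composition $\alpha'$ satisfies $f_\alpha\leq rf_{\alpha'}$. Each such move raises a partial sum by one, so after at most $qr$ moves we reach a strictly decreasing composition $\beta$. We have $r\leq q\beta_1$ and $r\leq\beta_1^2$. If $F$ has the fewest flags among the faces of rank $\beta_1$, then $\phi(F)f_\beta(P)\leq\phi(P)$.
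\end{proof}

Taking $\alpha=(1,\ldots,1)$, we find a face $G$ with
\begin{equation}\label{crude}
\rk G\geq\sqrt r\qquad\text{and}\qquad\log\phi(G)\leq r^2\log r\leq(\rk G)^5.
\end{equation}
We will improve this by applying Lemma \ref{sort} to $G$ and a composition with very few parts.

For $0<i<r$, the {\bf flip} $\tau_i$ is the involution on flags that replaces $F_i$ by the other face between $F_{i-1}$ and $F_{i+1}$. Flips at nonadjacent ranks commute, and $\tau_i\tau_{i+1}\tau_i$ agrees with $\tau_{i+1}\tau_i\tau_{i+1}$ on any flag for which $[F_{i-1},F_{i+2}]$ is a triangle. Products of consecutive flips are the promotion operators of \cite{St09}. For $a<j\leq b$, induction on the number of flips gives the following two properties.
\begin{itemize}
\item[(U)] Applying $\tau_j,\tau_{j+1},\ldots,\tau_{b-1}$ in turn produces a flag whose face $H$ of rank $b-1$ satisfies $H\cap F_j=F_{j-1}$.
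\item[(D)] Applying $\tau_{j-1},\tau_{j-2},\ldots,\tau_{a+1}$ in turn produces a flag whose face $F$ of rank $a+1$ satisfies $F\leq F_j$ and $F\cap F_{j-1}=F_a$.
\end{itemize}

\begin{lemma}\label{stability}
If a polytope of rank $n$ is not a simplex, then a fraction at least $n^{-3}$ of its flags have some interval $[F_{i-1},F_{i+2}]$ that is not a triangle.
\end{lemma}

\begin{proof}
Suppose that the fraction is smaller. Given a flag $\Phi$ and $1\leq i,j\leq n$, let $v_i$ be the vertex of $\tau_1\cdots\tau_{i-1}\Phi$, and let $H_j$ be the facet of $\tau_{n-1}\cdots\tau_j\Phi$. By (U) and (D), we have $v_i\notin H_i$, and $v_i\in H_j$ whenever $i<j$. For $i>j$, consider the flags
$$(\tau_{n-1}\cdots\tau_{j+1})(\tau_1\cdots\tau_{i-1})\Phi\qquad\text{and}\qquad(\tau_1\cdots\tau_{i-2})(\tau_{n-1}\cdots\tau_j)\Phi.$$
The first has vertex $v_i$, and the second has facet $H_j$. Up to commutations, these two words have the common prefix $(\tau_{n-1}\cdots\tau_i)(\tau_1\cdots\tau_{j-1})$, followed by $\tau_{i-1}\cdots\tau_j\cdots\tau_{i-1}$ and by $\tau_j\cdots\tau_{i-1}\cdots\tau_j$, respectively. They are therefore related by $i-j-1$ braid moves.

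Altogether we use $\binom n3$ braid moves. If $\Phi$ is uniformly random, then each move is applied to a uniformly random flag, so there is some $\Phi$ for which all of them are valid. For this flag, $v_i\in H_j$ if and only if $i\neq j$. The inequalities that define the facets $H_j$ then cut out the simplex with vertices $v_1,\ldots,v_n$, so the polytope is equal to that simplex.
\end{proof}

\begin{proposition}\label{few parts}
If $G$ has rank $r$ and $\log\phi(G)\leq r^5$, then there is a composition $\alpha$ of $r$ with $O(\log r)$ parts such that $\log\big(\phi(G)/f_\alpha(G)\big)=O(r\log^3r)$. The implied constants are absolute.
\end{proposition}

\begin{proof}
We may assume that $r$ is large. We will descend from $G$ to $\emptyset$ at random, in stages, in such a way that all steps within a stage have similar numbers of choices on a logarithmic scale. This will force the stages to be simplices. Let
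$$\theta:=\log^2r,\qquad\lambda_s:=100\,\theta\,(1.1)^s,\qquad\epsilon_s:=\theta/\lambda_s\leq0.01,$$
and let $T=O(\log r)$ be minimal with $\lambda_T\geq r^6$. Define functions on the faces of $G$ by $Z_0:=\phi$ and
$$W_s(F):=e^{\theta\rk F}Z_s(F)^{1-\epsilon_s},\qquad Z_{s+1}(F):=W_s(F)+\sum_{H\lessdot F}Z_{s+1}(H).$$
All of these take the value 1 at $\emptyset$. Note that $Z_{s+1}(F)$ is the sum of $W_s(E)$ over all saturated chains $E\lessdot\cdots\lessdot F$. By induction, $\phi\leq Z_s\leq\big((r+1)e^{\theta r}\big)^s\phi$, and in particular $\log Z_T(G)\leq\lambda_T$.

Start at $G$ in stage $T$. From a face $F$ in stage $s$, take a {\bf step} to a facet $H$ with probability $Z_s(H)/Z_s(F)$. If $s\geq1$, then with the remaining probability $W_{s-1}(F)/Z_s(F)$, stay at $F$ and begin stage $s-1$. Stop at $\emptyset$ in stage 0. The outcome is a flag together with {\bf marks} $G=G_T\geq\cdots\geq G_0$ on it, where $G_s$ is the face at which stage $s$ begins. The probability of an outcome is
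\begin{equation}\label{outcome}
\frac1{Z_T(G)}\prod_{s=0}^{T-1}e^{\theta\rk G_s}Z_s(G_s)^{-\epsilon_s}\;\leq\;\frac{e^{\theta rT}}{\phi(G)}.
\end{equation}
This depends only on the marks, so flips of unmarked faces preserve probability.

Define the {\bf cost} in stage $s$ of a facet $H$ of $F$ to be $c_s(H,F):=\log\big(Z_s(F)/Z_s(H)\big)$. A face has at most $e^c$ facets of cost at most $c$. Call an event {\bf negligible} if its probability is at most $r^{O(1)}e^{-\theta/10}$. We claim that the following statements hold outside a negligible event.
\begin{enumerate}
\item The first step of stage $s$, if there is one, costs at most $1.1\lambda_s$.
\item If $s\geq1$ and the last step of stage $s$ goes from $F$ to $E$, then $W_{s-1}(E)/Z_s(F)\leq e^{-0.81\lambda_s}$.
\item Every step of stage $s$ costs at most $1.15\lambda_s$.
\item If $s\geq1$, every step of stage $s$ costs at least $0.8\lambda_s$.
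\item If $s\geq1$, any three consecutive steps of stage $s$ span a triangle.
\end{enumerate}
By the union bound, we may fix $s$ and the ranks of the steps in question.

(1) This is automatic for $s=T$. For $s<T$, moving the mark $G_s$ down by one step is an injection on the outcomes in which stage $s$ has a step. It multiplies the probability by $e^{\epsilon_sc-\theta}$, where $c$ is the cost of that step. If $c>1.1\lambda_s$, then this factor exceeds $e^{\theta/10}$, so such outcomes have total probability at most $e^{-\theta/10}$.

(2) Moving the mark $G_{s-1}$ up from $E$ to $F$ multiplies the probability by $e^{\theta-\epsilon_{s-1}c_{s-1}(E,F)}$. As before, we may therefore assume that $c_{s-1}(E,F)\geq0.9\lambda_{s-1}$. In that case,
$$W_{s-1}(E)/Z_s(F)\leq W_{s-1}(E)/W_{s-1}(F)\leq e^{-0.99\cdot0.9\lambda_{s-1}}=e^{-0.81\lambda_s}.$$

(3) Consider the step from $F_j$ to $F_{j-1}$. Apply (U) with $F_b=G_s$, and apply (1) to the flipped outcome. Outside a negligible event, $F_{j-1}$ is the intersection of $F_j$ with a facet of $G_s$ of cost at most $1.1\lambda_s$. Given the history up to $F_j$, at most $e^{1.1\lambda_s}$ steps have this form. The chance of taking one of them that costs more than $1.15\lambda_s$ is at most $e^{-0.05\lambda_s}$.

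(4) Suppose that the step from $F_j$ to $F_{j-1}$ costs less than $0.8\lambda_s$, and apply (D) with $F_a=G_{s-1}$. In the flipped outcome, the last step of the stage goes from a face $F$ to $E=F\cap F_{j-1}$, where $F_{j-1}$ is a facet of cost less than $0.8\lambda_s$ in a face that has already been visited. Given the history up to $F$, there are at most $re^{0.8\lambda_s}$ such faces $E$. The chance of stepping to $E$ and ending the stage there is $W_{s-1}(E)/Z_s(F)$. Hence the flipped outcomes that satisfy (2) have total probability at most $re^{-0.01\lambda_s}\leq re^{-\theta}$.

(5) Suppose that three steps traverse $A\gtrdot F\gtrdot E\gtrdot C$, and that $[C,A]$ is a polygon with at least four sides. Let $F'$ and $F''$ be the two sides adjacent to $F$, with $F'\cap F=E$. They can be brought into the flag by one flip and by two flips, respectively, so by (3) we may assume that both cost at most $1.15\lambda_s$ as facets of $A$. Since $F'\cap F''=C$, the pair $(F',F'')$ determines the three steps up to two choices. Given the history up to $A$, this leaves at most $2e^{2.3\lambda_s}$ triples of steps. Each one that is consistent with (4) has probability at most $e^{-2.4\lambda_s}$. This completes the proof of the claim.

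Conditional on the marks, the flag is uniformly distributed in each interval $[G_{s-1},G_s]$. By (5) and Lemma \ref{stability}, all of these intervals are simplices outside a negligible event. By (3), we may also assume that $\phi(G_0)\leq e^{115\theta r}$. With probability at least $1/2$, the marks therefore lie on at most $r!\,e^{115\theta r}$ flags. By \eqref{outcome}, the number of possible sequences of marks is at least
$$\phi(G)\big/\big(2\,r!\,e^{(115+T)\theta r}\big).$$
There are at most $(r+1)^T$ possibilities for their ranks, and the most common one gives the required composition.
\end{proof}

\begin{proposition}\label{linear}
For every $N$, every polytope $P$ of sufficiently large dimension has a face $G$ with $\dim G\geq N$ and $\nu(G)\leq55\dim G$.
\end{proposition}

\begin{proof}
Take a face as in \eqref{crude}, and let $r$ now denote its rank. By Proposition \ref{few parts} and Lemma \ref{sort}, it has a face $F$ of rank $\Omega(r/\log r)$ with $\log\phi(F)=O(r\log^3r)$. Thus $\rk F$ tends to infinity with $\dim P$, and eventually
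\begin{equation}\label{subquadratic}
\log\phi(F)\leq(\rk F)^{3/2}.
\end{equation}

A $d$-polytope with $\nu$ facets has at most $2\,d!\,(2e\nu/d)^{d/2}$ flags. Indeed, pulling the vertices of its dual triangulates the boundary, which cannot decrease the number of flags. By the upper bound theorem \cite{McMullen}, the resulting simplicial polytope has at most $2\sum_{i\leq d/2}\binom\nu i\leq2(2e\nu/d)^{d/2}$ facets.

Let $\phi_d$ be the least number of flags of a $d$-face of $P$, and put $y_d:=\log(\phi_d/d!)\geq0$. If a face attaining the minimum has $\nu$ facets and $d\geq2$, then
$$y_d-y_{d-1}\;\geq\;\log(\nu/d)\;\geq\;2y_d/d-3.$$
Suppose that $N\geq2$ and that $P$ has no face as in the statement. Then $y_d-y_{d-1}>4$ for all $d\geq N$, so $z_d:=y_d-3d$ satisfies $z_{5N}\geq N$. We also have $z_d-z_{d-1}\geq2z_d/d$, which means that $z_d/(d(d-1))$ is nondecreasing. Hence $\log\phi_d\geq z_d\geq d(d-1)/(25N)$ for all $5N\leq d\leq\dim P$. This contradicts \eqref{subquadratic} when $\dim P$ is large.
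\end{proof}

\section{The error term}
We now find a face on which the last term in Theorem \ref{nikulin} is small.

\begin{proposition}\label{defect}
For all $k\geq1$ and $D>0$, every polytope $P$ of sufficiently large dimension has a face $G$ with $\dim G\geq k$ and $I_k(G)>D\,w_{k-1}(G)$.
\end{proposition}

\begin{proof}
Put $\eta:=2^{-D-2}$, and choose $J$ with $\frac\eta4\sum_{j=1}^J\frac1j>110e$. By Proposition \ref{linear}, we may replace $P$ by a face and assume that $d:=\dim P\geq2(k+J)$ and $\nu(P)\leq55d$. Suppose that $I_k(G)\leq Dw_{k-1}(G)$ for all faces $G$ of dimension at least $k$. For $j\geq0$, let
$$A_j(G):=\sum_{\substack{E_0\lessdot\cdots\lessdot E_j\leq G\\ \dim E_0=k-1}}w(E_j,G).$$
We will derive incompatible upper and lower bounds for these numbers.

Let $U(G):=\sum_{\dim E=k-1}u(E,G)$ and $B(G):=A_0(G)-U(G)$. If $\dim G<k$, then $B(G)=0$ and $A_j(G)=0$ for all $j\geq1$. If $\dim G\geq k$, then
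$$2^{-D}A_0(G)\leq U(G)\leq\tfrac12A_0(G).$$
Here the upper bound follows from the degree bound on $g$-polynomials. The lower bound follows from Jensen's inequality, since Equation \eqref{I} shows that the mean of the exponents $r_{EG}-2i$ in $U(G)$ is $I_k(G)/w_{k-1}(G)\leq D$. Writing $c:=\dim G-k+1$, we deduce from Lemma \ref{harmonic} that
\begin{align*}
\sum_{\emptyset<H<G}A_j(H)\,x(H,G)&=(c-j)A_j(G),\\
\sum_{\emptyset<H<G}B(H)\,x(H,G)&\leq c\big(B(G)-\tfrac14U(G)\big)\leq(1-\eta)\,c\,B(G).
\end{align*}

Fix $1\leq j\leq J$. Among the faces of dimension at least $k$, choose $G$ to maximize the ratio $\rho:=A_j(G)/B(G)$. Then $\rho>0$, and $A_j(H)\leq\rho B(H)$ for every face $H$. The last two formulas give $c-j\leq(1-\eta)c$, so $c\leq j/\eta$. Equation \eqref{covers} shows that $A_j(G)\leq c^jA_0(G)$, and therefore $\rho\leq2(j/\eta)^j$. We conclude that
\begin{equation}\label{upper}
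A_j(P)\leq2(j/\eta)^jA_0(P)\qquad\text{for all }1\leq j\leq J.
\end{equation}

Now consider a chain $E_0\lessdot\cdots\lessdot E_J$ in $P$ with $\dim E_0=k-1$, and let $p_i:=1-n(E_i)/n(E_{i-1})$, as in Lemma \ref{pull}. Since $d/2\leq n(E_i)\leq55d$, we have $\sum_ip_i\leq110$. Carleman's inequality \cite[Theorem 334]{HLP} states that
$$\sum_{j=1}^J(p_1\cdots p_j)^{1/j}\leq e\sum_{i=1}^Jp_i.$$
By our choice of $J$, there is some $j\leq J$ with $p_1\cdots p_j\leq\big(\frac\eta{4j}\big)^j$. Apply Lemma \ref{pull} to each term of $A_0(P)$, then to each of the resulting terms, and so on, leaving a term $p_1\cdots p_j\,w(E_j,P)$ alone as soon as its coefficient satisfies this bound. The process ends within $J$ rounds. Together with \eqref{upper}, it gives
$$A_0(P)\leq\sum_{j=1}^J\Big(\frac\eta{4j}\Big)^jA_j(P)\leq2\sum_{j=1}^J4^{-j}A_0(P)<A_0(P),$$
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
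Let $G$ be the face provided by Proposition \ref{defect} with $D=2k^2$. If every $k$-face of $G$ had at least $2k+1$ facets, then we would have $w_k(G)\leq I_k(G)/(2k+1)$. Theorem \ref{nikulin} would then give
$$I_k(G)\leq(2k+1)(k-1)\,w_{k-1}(G)<2k^2\,w_{k-1}(G),$$
contrary to the choice of $G$.
\end{proof}

\begin{corollary}\label{cube}
A polytope of dimension at least $d(k)$ with no triangular 2-face has a $k$-face that is a combinatorial cube.
\end{corollary}

\begin{proof}
Blind and Blind \cite{BB} proved that a $k$-polytope with no triangular 2-face has at least $2k$ facets, with equality only for combinatorial cubes. Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
The cube--simplex conjecture also predicts a $k$-face with at most $2^k$ vertices. Theorem \ref{main} implies this for $k\leq3$. For $k\geq4$, a $k$-polytope with $2k$ facets can have more than $2^k$ vertices, and we have not proved the sharp vertex bound.
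\end{remark}

\end{document}
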